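\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Zk}{\mathbb Z^k}
\newcommand{\Ce}{C^{1+\epsilon}}
\newcommand{\e}{\varepsilon}
\newcommand{\ao}{\alpha_0}
\newcommand{\n}{\mathbf n}
\newcommand{\ba}{\mathbf a}
\newcommand{\h}{\mathbf h}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}

\begin{document}

\title[Invariant measures from hyperbolic homotopy data]{Absolutely continuous invariant measures for higher rank abelian actions with hyperbolic homotopy data}
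\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every $\Ce$ action of $\Zk$ on a torus or an infranilmanifold preserves an absolutely continuous measure, provided that its homotopy data contain a hyperbolic element and have no rank one factor. The Lyapunov exponents may be multiple, proportional or resonant, and no element of the action itself is assumed to be Anosov.

We also show that this is the only invariant measure that projects to Haar measure, that the semiconjugacy to the algebraic model is a measurable isomorphism, and that the two actions have the same Lyapunov exponents. In particular, this proves a conjecture of Katok and Rodriguez Hertz.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Invariant measures and homotopy data}
A typical Anosov diffeomorphism of a torus has no absolutely continuous invariant measure. For an action of a higher rank abelian group, the homotopy type alone can force such a measure to exist. Kalinin and Katok \cite{KK} discovered this for $\Zk$ actions on $\mathbb T^{k+1}$ homotopic to linear Cartan actions, by adapting the geometric method of Katok and Spatzier \cite{KS} to the non-uniformly hyperbolic setting. The closest later results are the following.
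\smallskip

\begin{enumerate}
\item For Cartan data, Katok and Rodriguez Hertz \cite{KRH1} proved that only one invariant measure projects to Haar measure, and that the semiconjugacy to the linear action is a measurable isomorphism.
\item Building on \cite{KKRH}, they proved absolute continuity on infranilmanifolds for \emph{strongly simple} data, that is, when all exponents are simple and no two are proportional \cite{KRH2}. They obtained uniqueness in the absence of resonances, and conjectured it for all strongly simple data \cite[Section 2.2]{KRH2}.
\item Rodriguez Hertz and Wang \cite{RW} proved that an action whose data have no rank one factor is smoothly conjugate to an affine action, provided that it is $C^\infty$ and itself contains an Anosov diffeomorphism.
\end{enumerate}
\smallskip

The results in (1) and (2) rely on one-dimensional coarse Lyapunov foliations. They exclude complex eigenvalues, Jordan blocks and symplectic data. An extension to certain multiple and positively proportional exponents, based on normal forms, is proposed in \cite{KRH2}.

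Here we remove these restrictions and keep the $\Ce$ regularity of \cite{KK}. Normal forms are not available in this regularity. Instead we cut the unstable manifolds of both actions into one-dimensional affine layers, and show that the semiconjugacy matches these layers one to one by linear maps. The key step, Proposition~\ref{key}, is a statement in abstract ergodic theory. It applies although conditional measures projected to a layer need not be locally finite, and although Lyapunov hyperplanes need not act ergodically.

Several ideas are borrowed. The use of Lyapunov hyperplanes to obtain translation invariance comes from \cite{KS,KK}, and the entropy of a layer is computed in the manner of Ledrappier and Young \cite{LY}. Entropy relative to a factor is used in a similar way in \cite{EL,BRW}. Holonomy invariant measures on flag bundles go back to \cite{L2}, and the limit measures of Section~\ref{s-transverse} are related to the sceneries of \cite{H}. The intersection argument of Section~\ref{s-unique} follows the idea of the index argument in \cite{KRH2}.

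\subsection{Formulation of results}
Let $X$ be a compact infranilmanifold, for example a torus, and let $\lambda$ be its Haar measure. Let $\ao$ be an action of $\Zk$ by automorphisms of $X$. An action $\alpha$ on $X$ has \emph{homotopy data} $\ao$ if $\alpha(\n)$ is homotopic to $\ao(\n)$ for every $\n\in\Zk$. We impose two conditions.
\smallskip

$(\mathcal H)$ \emph{Some element of $\ao$ is hyperbolic.}

$(\mathcal N)$ \emph{The action $\ao$ has no rank one factor.}
\smallskip

On a nilmanifold, $(\mathcal N)$ holds if and only if $\Zk$ has a subgroup $\Sigma\cong\Z^2$ whose non-identity elements act ergodically \cite[Section 2]{RW}. We use it only in this form. On an infranilmanifold, $(\mathcal N)$ refers to the lift of a finite index subgroup to the nilmanifold cover. Cartan data and strongly simple data satisfy both conditions.

\begin{theorem}\label{main}
Let $\alpha$ be an action of $\Zk$ by $\Ce$ diffeomorphisms of $X$, $\epsilon>0$, whose homotopy data satisfy $(\mathcal H)$ and $(\mathcal N)$. Then $\alpha$ has an ergodic absolutely continuous invariant probability measure.
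\end{theorem}

The two actions are related by the following standard lemma.

\begin{lemma}\label{franks}
After the elements of $\ao$ are composed with suitable translations, there is a continuous surjection $h:X\to X$, homotopic to the identity, with $h\circ\alpha=\ao\circ h$.
\end{lemma}

\begin{proof}
Let $A=\ao(\ba)$ be hyperbolic. By Franks' theorem \cite{F} the equation $h\circ\alpha(\ba)=A\circ h$ has a solution homotopic to the identity. The solution is determined by a choice of lifts of $\alpha(\ba)$ and $A$ that induce the same automorphism of the deck group. Two such lifts of $A$ differ by a central translation. They are also conjugate by one, since $1$ is not an eigenvalue. Hence any two solutions differ by a translation. Now $\ao(-\n)\circ h\circ\alpha(\n)$ is a solution for every $\n$. So $h$ intertwines $\alpha(\n)$ with an affine map, and these maps form an action because $h$ is onto.
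\end{proof}

From now on $\ao$ denotes this affine action. An $\alpha$-invariant probability measure $\mu$ is called \emph{large} if $h_*\mu=\lambda$. Large measures exist by the Markov--Kakutani theorem. Their ergodic components are large, because $\lambda$ is ergodic. Our main technical result concerns such measures on an arbitrary manifold.

\begin{theorem}\label{exponents}
Let $\ao$ be an action by automorphisms of a nilmanifold $X$ satisfying $(\mathcal H)$ and $(\mathcal N)$. Let $\alpha$ be a $\Ce$ action of $\Zk$ on a closed manifold $M$, let $h:M\to X$ be continuous with $h\circ\alpha=\ao\circ h$, and let $\mu$ be an ergodic $\alpha$-invariant measure with $h_*\mu=\lambda$.

Then every Lyapunov exponent of $\ao$ is a Lyapunov exponent of $(\alpha,\mu)$, with at least the same multiplicity. In particular $\dim M\ge\dim X$. If $\dim M=\dim X$, then the exponents coincide and $\mu$ is absolutely continuous.
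\end{theorem}

Theorem~\ref{main} is contained in the next statement, which includes the conjecture from \cite{KRH2}.

\begin{theorem}\label{unique}
In the setting of Theorem~\ref{main} there is exactly one large measure $\mu$. It is ergodic and absolutely continuous, and its Lyapunov exponents, with multiplicities, are those of $\ao$. The semiconjugacy $h$ is injective on a set of full measure $\mu$.
\end{theorem}

\begin{corollary}
The actions $(\alpha,\mu)$ and $(\ao,\lambda)$ are measurably isomorphic. In particular they have the same entropy function, and $\alpha(\n)$ is Bernoulli whenever $\ao(\n)$ is.
\end{corollary}

\begin{remark}
Condition $(\mathcal N)$ cannot be dropped. Suppose that $\ao$ has a direct factor generated by one hyperbolic toral automorphism. Replace this automorphism by a nearby diffeomorphism with no absolutely continuous invariant measure. The resulting action has none either. We do not treat data that violate $(\mathcal H)$, for which Lemma~\ref{franks} is not available.
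\end{remark}

\begin{remark}
Brown, Rodriguez Hertz and Wang \cite[Section 13]{BRW} showed that an exponent which contributes entropy to a measurable factor is \emph{proportional} to an exponent of the total action. For the factors considered here, Theorem~\ref{exponents} gives equality and controls the multiplicity.
\end{remark}

\section{Leaf relations and invariant coordinates for $\alpha$}

\subsection{Preliminaries}

\subsubsection{Leaf relations}
Let $\Zk$ act on a Lebesgue probability space $(Y,m)$, preserving $m$. We write the action as $x\mapsto\n x$, fix $\ba\in\Zk$, and denote its action by $f$. Statements about points or pairs of points are understood to hold after a null set is removed from $Y$. We identify measurable partitions with $\sigma$-algebras and write $m_x^\xi$ for conditional measures.

An invariant equivalence relation $\cR$ is a \emph{leaf relation} if there is a measurable partition $\xi$ such that the partitions $\xi_j=f^{-j}\xi$ increase to the partition into points as $j\to+\infty$, and
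$$
\cR(x)=\bigcup_{j\in\Z}\xi_j(x),\qquad \h(\cR):=H(\xi_1|\xi_0)<\infty .
$$
Every class is then a countable union of elements of $\xi$. Let $\xi'$ be another such partition, for example $\n^{-1}\xi$. Then $\xi\vee\xi'$ cuts the elements of $\xi$ and $\xi'$ into countably many pieces, and on these pieces the two systems of conditional measures are proportional. The information functions that define $\h(\cR)$ for $\xi$ and for $\xi'$ thus differ by a coboundary, so $\h(\cR)$ does not depend on $\xi$.

For an invariant $\sigma$-algebra $\cF$, the partition $\xi\vee\cF$ defines a leaf relation $\cR_\cF\subset\cR$. For invariant $\cF\subset\cF'$, we write $\h(\cF'|\cF)$ for the entropy of $f$ on $\cF'$ relative to $\cF$.

\begin{lemma}\label{basic}
\begin{enumerate}
\item Every $f$-invariant function is constant on the classes of $\cR$.
\item Suppose that $\eta:\cR\to\R$ is measurable, $\eta(x,z)=\eta(x,y)+\eta(y,z)$, and $\eta(fx,fy)=\eta(x,y)$. Then $\eta=0$.
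\item $\h(\cR_\cF)-\h(\cR_{\cF'})\le\h(\cF'|\cF)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For bounded invariant $F$, the norm $\|F-\mathbb E(F|\xi_j)\|_2$ does not depend on $j$ and tends to $0$ as $j\to+\infty$.

(2) Choose $x,y$ independently in the same element of $\xi_j$. The distribution of $\eta(x,y)$ does not depend on $j$. On the elements of $\xi$ we have $\eta(x,y)=b(y)-b(x)$ with $b$ measurable, so this distribution tends to $\delta_0$ as $j\to+\infty$.

(3) Let $\cP\subset\cF'$ be a finite partition and $\cP_i^j=\bigvee_{l=i}^jf^{-l}\cP$. Then
$$
n\h(\cR_\cF)=H(\xi_n|\xi_0\vee\cF)\le H(\cP_{-r}^{n+r}|\cF)+nH(\xi_1|\xi_0\vee\cF\vee\cP_{-r}^r).
$$
Divide by $n$, let $n\to\infty$, then let $r\to\infty$ and let $\cP$ increase to $\cF'$.
\end{proof}

\subsubsection{Coordinates}
A \emph{coordinate} on $\cR$ consists of measurable functions $u,\eta:\cR\to\R$ and a measurable cocycle $\kappa:\Zk\times Y\to\R$ such that
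\begin{align*}
u(x,z)&=u(x,y)+e^{-\eta(x,y)}u(y,z),& u(\n x,\n y)&=e^{\kappa(\n,x)}u(x,y),\\
\eta(x,z)&=\eta(x,y)+\eta(y,z),& \eta(\n x,\n y)&=\eta(x,y)+\kappa(\n,y)-\kappa(\n,x).
\end{align*}
It has \emph{exponent} $\chi$, a linear functional with $\chi(\ba)>0$, if $\kappa(\ba,\cdot)$ is bounded and $\kappa(l\n,x)/l\to\chi(\n)$ as $l\to\infty$ for all $\n$. A coordinate $\tau$ is \emph{linear} if $\eta=0$, $\kappa(\n,x)=\chi(\n)$, and $\tau$ is uniformly bounded on pairs that lie in the same element of $\xi$.

To \emph{rescale} $u$ by a measurable function $b$ means to replace $u,\eta,\kappa$ by
$$
e^{b(x)}u(x,y),\qquad \eta(x,y)+b(y)-b(x),\qquad \kappa(\n,x)+b(\n x)-b(x).
$$
We choose measurably a base point $x_0$ in each element $\xi(x)$, and put $U(x)=u(x_0,x)$ and $T(x)=\tau(x_0,x)$. The set $\{u=0\}$ is a leaf relation, with partition $\xi\vee U$. On each element of $\xi_j$, $j\ge0$, the function $U\circ f^j$ is an affine function of $U$. The same holds for $T$.

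\begin{lemma}\label{ruelle}
If $\tau$ is a linear coordinate with exponent $\chi$, then
$$\h(\cR)-\h(\{\tau=0\})\le\chi(\ba).$$
\end{lemma}

\begin{proof}
It suffices to prove the bound $\chi(\ba)+2$ when $e^{\chi(\ba)}\ge2$, and to apply it to large multiples of $\ba$. Let $\h'=\h(\{\tau=0\})$. Let $Q_j$ be the partition according to the dyadic interval of length in $(\frac12e^{-j\chi(\ba)},e^{-j\chi(\ba)}]$ that contains $T$. Choose $p$ with $H(\xi_1|\xi_0\vee Q_p)\le\h'+1$. For $j<n$, the partition $\xi_j\vee Q_{n+p}$ determines $f^{-j}Q_p$ up to two choices. Hence
$$
n\h(\cR)\le H(Q_{n+p}|\xi_0)+\sum_{j<n}H(\xi_{j+1}|\xi_j\vee Q_{n+p})\le n\big(\chi(\ba)+\h'+2\big)+O(1).\qedhere
$$
\end{proof}

\subsection{Affine structures on layers of unstable manifolds}
We now turn to the setting of Theorem~\ref{exponents}. Fix $\ba$ on which distinct exponents of $(\alpha,\mu)$ and of $\ao$ take distinct values, and on which no nonzero exponent vanishes. Then $\ao(\ba)$ is hyperbolic by $(\mathcal H)$.

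Put $f=\alpha(\ba)$ and $g=f^{-1}$. Let $\beta_1>\dots>\beta_p>0$ be the positive exponents of $f$. The corresponding Lyapunov spaces $E_1,\dots,E_p$ are $\alpha$-invariant, and each belongs to a single exponent of $\alpha$. For regular $x$ put $V_0(x)=\{x\}$ and
$$
V_q(x)=\Big\{y:\ \limsup_{n\to\infty}\tfrac1n\log d(g^nx,g^ny)\le-\beta_q\Big\},\qquad W^u(x)=V_p(x).
$$
By the stable manifold theorem \cite{R}, for almost every $x$ the set $V_q(x)$ is a $C^1$ immersed Euclidean space, tangent at $x$ to $E_1\oplus\dots\oplus E_q$. On its compact subsets, $\|Dg^n|_{TV_q}\|=O(e^{-(\beta_q-\delta)n})$ for every $\delta>0$.

Embed $M$ in a Euclidean space, and extend all maps to a neighborhood by composing with the nearest point projection. Given $\beta>0$, write $w_n\sim w'_n$ if $\limsup\frac1n\log|w_n-w_n'|<-\beta$. Let $E^\beta$ be the Lyapunov space of $f$ with exponent $\beta$, or zero if $\beta$ is not an exponent.

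\begin{lemma}\label{asymptotic}
Let $x$ be regular. Suppose that $\limsup\frac1n\log|w_n|\le-\beta$ and $w_{n+1}\sim D_{g^nx}g\,w_n$. Then $w_n\sim D_xg^nv$ for a unique $v\in E^\beta(x)$.
\end{lemma}

\begin{proof}
We may replace $w_n$ by its projection to $T_{g^nx}M$. The Lyapunov projections grow subexponentially, so we may treat separately the component $w_n'$ in each space $E^{\beta'}$, $\beta'\in\R$. For some $\delta>0$ the vectors $v_n=(D_xg^n)^{-1}w_n'$ satisfy $|v_{n+1}-v_n|=O(e^{(\beta'-\beta-\delta)n})$. If $\beta'=\beta$, they converge exponentially fast to the required vector $v$. If $\beta'>\beta$, summing the increments from $0$ to $n$ gives $w_n'\sim0$. If $\beta'<\beta$, then $v_n\to0$, and summing from $n$ to $\infty$ gives $w'_n\sim0$. Uniqueness is clear.
\end{proof}

Since $Dg$ is H\"older continuous, the lemma applies with $\beta=\beta_q$ to two kinds of sequences. It gives a vector $\pi_q(x,y)\in E_q(x)$ for every $y\in V_q(x)$, and a linear map $P_{yx}:E_q(y)\to E_q(x)$ for every regular $y\in W^u(x)$. They are characterized by
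$$
g^ny-g^nx\sim D_xg^n\,\pi_q(x,y),\qquad D_yg^nv\sim D_xg^nP_{yx}v .
$$
Uniqueness shows that $P_{xx}=\mathrm{Id}$, $P_{zx}=P_{yx}P_{zy}$, and
\begin{equation}\label{picocycle}
\pi_q(x,z)=\pi_q(x,y)+P_{yx}\pi_q(y,z).
\end{equation}
Together with Taylor's formula for $\alpha(\n)$, which commutes with $g$, it also shows that $\pi_q$ and $P$ are equivariant under $D\alpha(\n)$. Apply the lemma with $-\beta$ equal to the exact decay rate of $g^ny-g^nx$. For $y\ne x$ we see that this rate is one of the numbers $-\beta_q$. Hence
\begin{equation}\label{fibers}
\pi_q(x,y)=0\iff y\in V_{q-1}(x).
\end{equation}

\begin{lemma}\label{submersion}
For almost every $x$, the map $\pi_q(x,\cdot)$ is a $C^1$ submersion of $V_q(x)$ onto $E_q(x)$.
\end{lemma}

\begin{proof}
Let $\Pi_n$ be the projection to $T_{g^nx}M$ followed by the Lyapunov projection to $E_q(g^nx)$. Then $\pi_q(x,y)=\lim(D_xg^n)^{-1}\Pi_n(g^ny-g^nx)$. The difference of two consecutive terms has derivative
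$$
(D_xg^{n+1})^{-1}\Pi_{n+1}(D_{g^ny}g-D_{g^nx}g)D_yg^n .
$$
Along $V_q(x)$ its norm is at most $e^{-(\epsilon\beta_q-o(1))n}$, uniformly on compact sets. So $\pi_q(x,\cdot)$ is $C^1$, and its derivative at $x$ is $\Pi_0$. Thus it is a submersion near $x$, and its image contains a ball around $0$. Almost every $g$-orbit returns infinitely often to a set where the sizes of these neighborhoods are bounded below. The global statement follows by equivariance.
\end{proof}

\subsection{The unstable relation and the semiconjugacy}
We use the following result of Ledrappier and Young \cite[Part I, Lemma 3.1.1 and Corollary 5.3]{LY}, which holds for $\Ce$ diffeomorphisms by \cite{B}: \emph{the unstable manifolds form a leaf relation whose entropy is $\h_\mu(f)$.} If $f$ is not ergodic, it is applied to the ergodic components.

Write $X=N/\Gamma$. Let $\rho(\n)$ be the automorphism of $N$ that induces $\ao(\n)$, and let $N^u,N^s$ be the unstable and stable subgroups of $\rho(\ba)$. They act freely on $X$. Since $h$ is continuous, it maps $W^u(x)$ into the unstable leaf $N^uh(x)$. So we can define $\phi(x,y)\in N^u$ by
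$$
h(y)=\phi(x,y)h(x),\qquad y\in W^u(x).
$$
The map $\phi(x,\cdot)$ is continuous on $W^u(x)$, and
$$
\phi(x,z)=\phi(y,z)\phi(x,y),\qquad \phi(\alpha(\n)x,\alpha(\n)y)=\rho(\n)\phi(x,y).
$$

We may assume that $\phi$ is uniformly bounded on the elements of the partition $\xi$. To arrange this, refine $\xi$ by $\bigvee_{j\ge0}f^jh^{-1}\cP$, where $\cP$ is a finite partition of $X$ into small sets with piecewise smooth boundaries. By the Borel--Cantelli lemma, almost no orbit of $\ao(-\ba)$ approaches these boundaries exponentially fast. Hence the new partition defines the same leaf relation.

\subsection{One-dimensional layers}
The real Jordan decomposition gives $\rho=\rho_c\rho_+$, where $\rho_c$ and $\rho_+$ are commuting actions by automorphisms of $N$. The closure $\mathbb K$ of $\rho_c(\Zk)$ is a compact abelian group, and $\rho_+$ has positive eigenvalues.

Let $Y$ be the space of triples $\hat x=(x,\mathbf e,\varkappa)$, where $\varkappa\in\mathbb K$ and $\mathbf e=(e_1,\dots,e_d)$ lists orthonormal bases of $E_1(x),\dots,E_p(x)$ in this order. A linear isomorphism acts on orthonormal bases through the Gram--Schmidt process. So $\Zk$ acts on $Y$, by $D\alpha$ on $\mathbf e$ and by $\rho_c$ on $\varkappa$. Declare $(x,\mathbf e,\varkappa)$ to be equivalent to $(y,P_{xy}\mathbf e,\varkappa)$ for $y\in W^u(x)$. This is an invariant relation $\cW$ on $Y$.

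\begin{lemma}\label{frames}
There is an ergodic invariant measure $m$ on $Y$, projecting to $\mu$, whose conditional measures on the fibers are invariant under the maps $P_{xy}$. The relation $\cW$ is a leaf relation, and $\h(\cW)=\h_m(f)=\h_\mu(f)$.
\end{lemma}

\begin{proof}
Measurable families of probability measures on the fibers form a weakly compact convex set. Consider the families that are $P$-invariant along the elements of $\xi_{-D}$. If we trivialize the bundle by transport from a measurable section of $\xi_{-D}$, these are just the $\xi_{-D}$-measurable families. So they form a nonempty closed convex subset. The intersection over $D\ge0$ is nonempty and $\Zk$-invariant. By the Markov--Kakutani theorem it contains invariant measures. Let $m$ be an extreme point among them.

Lift $\xi$ to $Y$ along $\cW$, and denote the lift again by $\xi$. Its conditional measures are the lifts of the original ones. So $\cW$ is a leaf relation with $\h(\cW)=\h_\mu(f)$. An invariant subset of $Y$ is $\cW$-saturated by Lemma~\ref{basic}(1), and its fiber measure is constant because $\mu$ is ergodic. Hence extremality of $m$ implies ergodicity.

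Finally, $Df$ has a single exponent on each $E_q$, so $f^n$ acts on the fibers with Lipschitz constant $e^{o(n)}$. The fibers are compact manifolds. Hence the fiber entropy vanishes and $\h_m(f)=\h_\mu(f)$.
\end{proof}

\subsubsection{Layers of $\alpha$}
Let $e_i\in E_q$. Define $\cW_i\subset\cW$ by the conditions that $y\in V_q(x)$ and that $\pi_q(x,y)$ lies in the span of $e_1,\dots,e_i$. Put
\begin{gather*}
u_i(\hat x,\hat y)=\langle\pi_q(x,y),e_i(\hat x)\rangle,\qquad
e^{\eta_i(\hat x,\hat y)}=\langle P_{xy}e_i(\hat x),e_i(\hat y)\rangle,\\
e^{\kappa_i(\n,\hat x)}=\langle D\alpha(\n)e_i(\hat x),e_i(\n\hat x)\rangle .
\end{gather*}
We have $\cW_d=\cW$. By \eqref{picocycle} and \eqref{fibers}, $u_i$ is a coordinate on $\cW_i$ and $\{u_i=0\}=\cW_{i-1}$, where $\cW_0$ is the diagonal. Its exponent $\tilde\chi_i$ is the exponent of $\alpha$ on $E_q$. The function $\eta_i$ is defined on all of $\cW$, and it satisfies the identities of a coordinate there.

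\subsubsection{Layers of $\ao$}
Choose in each Lyapunov subspace of the Lie algebra of $N^u$ a basis in which $\rho_+$ is triangular. List these bases so that the exponents satisfy $\chi_1(\ba)\ge\dots\ge\chi_{d_0}(\ba)>0$. Exponents add under the Lie bracket. So the first $j$ vectors span the Lie algebra of a normal subgroup $N_j$ of $N^u$, and $\rho_+(\n)$ acts on $N_j/N_{j-1}\cong\R$ by $e^{\chi_j(\n)}$.

The function $\hat\phi(\hat x,\hat y)=\varkappa^{-1}\phi(x,y)$ on $\cW$ is $\rho_+$-equivariant. Let $\cT_j=\{\hat\phi\in N_j\}$. Then $\tau_j=\hat\phi\bmod N_{j-1}$ is a linear coordinate on $\cT_j$ with exponent $\chi_j$, and $\{\tau_j=0\}=\cT_{j-1}$. Note that $\cT_{d_0}=\cW$ and $\cT_0=\cW_\cB$, where $\cB$ is the $\sigma$-algebra pulled back from $X$.

\section{Proof of Theorem~\ref{exponents}}

\subsection{Invariant functions along the walls of Weyl chambers}
For a linear functional $\chi$, let $\cZ_\chi$ be the $\sigma$-algebra of sets $E\subset Y$ such that $m(\n E\,\triangle\,E)\to0$ as $\chi(\n)\to0$. It is invariant. A map $F$ into a separable metric space is $\cZ_\chi$-measurable if $F\circ\n\to F$ in measure as $\chi(\n)\to0$. This $\sigma$-algebra plays the role of the ergodic decomposition for the hyperplane $\ker\chi$. Put $\cZ=\bigvee_j\cZ_{\chi_j}$.

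The next lemma is the only place where $(\mathcal N)$ is used. We need the fact that a $\Z^2$ action by nilmanifold automorphisms is mixing if all its non-identity elements are ergodic \cite{GS}.

\begin{lemma}\label{independent}
The $\sigma$-algebras $\cB$ and $\cZ$ are independent.
\end{lemma}

\begin{proof}
It suffices to show that if $\cB$ is independent of an invariant $\sigma$-algebra $\cF$, then it is independent of $\cF\vee\cZ_\chi$. Let $F,G,G'$ be bounded functions, measurable with respect to $\cB,\cF,\cZ_\chi$ respectively, with $\int F=0$. Since $\Sigma$ has rank two, it contains distinct elements $\n_i$ with $\chi(\n_i)\to0$. By independence and mixing, for each $l$,
$$
\langle(FG)\circ\n_i,(FG)\circ\n_l\rangle=\langle F\circ\n_i,F\circ\n_l\rangle\langle G\circ\n_i,G\circ\n_l\rangle\to0\quad\text{as }i\to\infty .
$$
So $(FG)\circ\n_i\to0$ weakly in $L^2$, while $G'\circ\n_i\to G'$ in norm. Hence $\int FGG'=\int(FGG')\circ\n_i\to0$.
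\end{proof}

The following proposition holds for any ergodic $\Zk$ action on a Lebesgue space $(Y,m)$.

\begin{proposition}\label{key}
Let $\cR$ be a leaf relation, $u$ a coordinate on $\cR$ with exponent $\tilde\chi$, and $\tau$ a linear coordinate on $\cR$ with exponent $\chi$. Suppose that
\begin{enumerate}
\item[(a)] $u(x,y)=0$ implies $\tau(x,y)=0$;
\item[(b)] $\tau$ does not vanish identically;
\item[(c)] $\cZ_\chi$-measurable functions are constant on the classes of $\cR$.
\end{enumerate}
Then $\tilde\chi=\chi$, and there is a measurable function $c$ with nonzero values such that
\begin{equation}\label{slope}
\tau(x,y)=c(x)u(x,y),\qquad c(\n x)e^{\kappa(\n,x)}=e^{\chi(\n)}c(x).
\end{equation}
\end{proposition}

Its proof occupies Sections~\ref{s-predict}--\ref{s-transverse}. The relations \eqref{slope} are not affected by rescaling $u$, apart from a change of $c$. We begin by rescaling with $b(x)=\sup_{j\ge0}\kappa(-j\ba,x)$. This replaces $\kappa(\ba,\cdot)$ by $\max(\kappa(\ba,\cdot)-b,0)$. So we may assume that
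$$
0\le\kappa(\ba,x)\le C_1,\qquad \kappa(j\ba,x)\to\infty\ \text{ as }j\to+\infty .
$$

\subsection{An entropy estimate}\label{s-predict}
By (a), $T$ is a function of $U$ on each element of $\xi$.

\begin{lemma}\label{atoms}
On almost every element of $\xi$, the distribution of $T$, and hence that of $U$, has no atoms.
\end{lemma}

\begin{proof}
Let $F(x)=m_x^\xi\{\tau(x,\cdot)=0\}$, so that $F(f^jx)=m_x^{\xi_j}\{\tau(x,\cdot)=0\}$. By martingale convergence, $F(f^jx)\to1$ almost everywhere on $\{F>0\}$. By recurrence, $F=1$ on this set. The set is $\Zk$-invariant, because the conditional measures of $\xi$ and $\n^{-1}\xi$ are proportional. By ergodicity and (b) it is null.
\end{proof}

Fix an integer $\ell\ge1$ and a number $\delta>0$. Put $A=f^\ell$ and $\xi^j=A^{-j}\xi$, and fix an integer $B>e^{C_1\ell}$. For $y\in\xi(x)$ we have
\begin{equation}\label{scale}
u(A^jx,A^jy)=\frac{U(y)-U(x)}{r_j(x)},\qquad\text{where } r_j(x)=e^{-\kappa(j\ell\ba,x)-\eta(x_0,x)} .
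\end{equation}
Let $r_j'=\min(1,\max(r_j,B^{-j}))$. Then $r'_0=1$ and $r'_j/B\le r'_{j+1}\le r'_j$. For almost every $x$ we have $r_j'(x)=r_j(x)$ for all large $j$.

Let $I_j(x)$ be the $B$-adic interval containing $U(x)$ whose length $s_j(x)$ lies in $(\delta r_j'/B,\delta r_j']$. Thus $s_0$ is constant and $s_j/s_{j+1}\in\{1,B\}$. Let $Q_j(x)$ be the dyadic interval containing $T(x)$ whose length lies in $(\frac12e^{-j\ell\chi(\ba)},e^{-j\ell\chi(\ba)}]$. We use the same letters for the partitions of $Y$ according to the values of these functions. Let $\nu$ be the distribution of $(U,T)$ on $\xi(x)$, and put
$$
J_j(x)=\log\frac{\nu(I_{j+1}\times Q_j)}{\nu(I_{j+1}\times Q_{j+1})}\ \ge0 .
$$
The next lemma says that $U$, read at its natural scale, predicts the next block of digits of $T$. The bound does not depend on the length $\ell$ of the block.

\begin{lemma}\label{predict}
For every $\ell$ there is $\delta>0$ such that $\int J_j\,dm\le6$ for infinitely many $j$.
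\end{lemma}

\begin{proof}
Let $\h'=H(\xi^1|\xi^0\vee U)$. We first show that if $\delta$ is small, then for all large $j$
\begin{equation}\label{step}
H(\xi^{j+1}\vee Q_{j+1}\,|\,\xi^j\vee I_{j+1})\le\h'+4 .
\end{equation}
Let $\cP=\xi^1\vee Q_1$. Then $H(\cP|\xi^0)<\infty$ and $H(\cP|\xi^0\vee U)=\h'$. So there is a partition $\mathcal U$, by the values of $U$ in intervals of a fixed length, with $H(\cP|\xi^0\vee\mathcal U)\le\h'+1$.

On each element of $\xi^j$, the partition $A^{-j}\mathcal U$ is given by intervals of values of $U$. By \eqref{scale}, their length is $r_j(x)$ times a fixed positive function of $A^jx$. Let $G_j$ be the set where this length is at least $s_{j+1}$. It is measurable with respect to $\xi^j\vee I_{j+1}$, and its complement has small measure if $\delta$ is small and $j$ is large. On $G_j$, the partition $\xi^j\vee I_{j+1}$ determines $A^{-j}\mathcal U$ up to two choices. So $G_j$ contributes at most $\h'+1+\log2$ to $H(A^{-j}\cP|\xi^j\vee I_{j+1})$. On the complement we drop the conditioning on $I_{j+1}$. The contribution is then at most $1$, because the information function of $\cP$ given $\xi^0$ is integrable. Finally, $A^{-j}\cP$ determines $\xi^{j+1}$, and it determines $Q_{j+1}$ up to three choices. This proves \eqref{step}.

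Put $R_j=I_j\times Q_j$ and $\zeta_j=\xi^j\vee I_0\vee\dots\vee I_j\vee Q_j$. We have
$$
\sum_{j<n}J_j=\log\frac{\nu(R_0)}{\nu(R_n)}-\sum_{j<n}\log\frac{\nu(R_j)}{\nu(I_{j+1}\times Q_j)} .
$$
The element $\zeta_0(x)$ has measure $\nu(R_0)$ in $\xi(x)$, and the set where $R_n=R_n(x)$ has measure at most $\nu(R_n)$. So the first term has integral at most $H(R_n|\zeta_0)$. On each element of $\zeta_j\vee s_{j+1}$, the numbers $\nu(I\times Q_j)/\nu(R_j)$, where $I$ runs over the subintervals of $I_j$ of length $s_{j+1}$, form a fixed probability vector. By Gibbs' inequality, the $j$-th term of the last sum has integral at least $H_j:=H(I_{j+1}|\zeta_j\vee s_{j+1})$. Thus
\begin{equation}\label{sumJ}
\sum_{j<n}\int J_j\,dm\le H(R_n|\zeta_0)-\sum_{j<n}H_j .
\end{equation}

We estimate $H(\zeta_n|\zeta_0)$ in two ways. By the chain rule and \eqref{step},
$$
H(\zeta_n|\zeta_0)\le\sum_{j<n}(\log2+H_j+\h'+4)+O(1).
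$$
On the other hand, $\zeta_0\vee R_n$ is coarser than $\xi^0\vee U\vee s_n$. Since $H(s_n)\le n\log2$ and $H(\xi^n|\xi^0\vee U)=n\h'$, we get
$$
H(\zeta_n|\zeta_0)\ge H(R_n|\zeta_0)+H(\xi^n|\xi^0\vee U\vee s_n)\ge H(R_n|\zeta_0)+n\h'-n\log2 .
$$
So the right side of \eqref{sumJ} is at most $(4+2\log2)n+O(1)$, and $4+2\log2<6$.
\end{proof}

\subsection{Boundedness along the walls of Weyl chambers}
If an element near $\ker\chi$ strongly expanded $u$, then $T$ would still vary on a set where $U$ is nearly constant. This would contradict Lemma~\ref{predict}. We now make this precise.

\begin{lemma}\label{tight}
The functions $\kappa(\n,\cdot)$ with $|\chi(\n)|\le1$ are uniformly bounded in measure.
\end{lemma}

\begin{proof}
We first choose constants. Fix a small $\e>0$ and put $K=e^{6/\e}$. Since $\tau$ is bounded on the elements of $\xi$, there is $C_2$ with the following property: if $|\chi(\n)|\le1$, then every element of $\xi\vee\n^{-1}\xi^j$ meets at most $C_2$ elements of $Q_j$. This constant does not depend on $\ell$, $j$ or $\n$. Put $\omega=\e^2/(2C_2K)$.

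Call a point $z$ \emph{good} if
\begin{itemize}
\item $m_z^\xi\{|u(z,\cdot)|\le\Lambda\}\ge1-\e$, and
\item $m_z^\xi\{\tau(z,\cdot)\in Q\}\le\omega$ for every interval $Q$ of length $e^{1-\ell\chi(\ba)}$.
\end{itemize}
By Lemma~\ref{atoms} we can choose $\Lambda$ and $\ell$ so that the good points have measure at least $1-2\e$. Take $\delta$ from Lemma~\ref{predict} and put $\Lambda'=\log(2B^3\Lambda/\delta)$. We claim that
\begin{equation}\label{tail}
m\{\kappa(\n,\cdot)\ge\Lambda'\}\le8\e\qquad\text{whenever }|\chi(\n)|\le1 .
\end{equation}
Since $\kappa(-\n,\n x)=-\kappa(\n,x)$, this will prove the lemma.

Fix such an $\n$ and a large $j$ with $\int J_j\le6$. Let $\mathcal Q(y)$ be the set of dyadic intervals $Q\subset Q_j(y)$ of length $|Q_{j+1}|$ such that
$$
\nu(I\times Q)\ge K^{-1}\nu(I\times Q_j(y))\quad\text{for some $B$-adic interval }I\ni U(y).
$$
On an element of $\xi\vee Q_j$, the ratios $\nu(I\times Q)/\nu(I\times Q_j)$ form a martingale indexed by the length of $I$. By Doob's inequality, the conditional probability that $Q\in\mathcal Q(y)$ is at most $K\nu(\R\times Q)/\nu(\R\times Q_j)$. Summing over $Q$ gives
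\begin{equation}\label{doob}
\int\#\mathcal Q(y)\,dm(y)\le K .
\end{equation}

Let $\xi'=\n^{-1}\xi^j$. For an element $C$ of $\xi'$, consider subsets of conditional measure at least $1-2\e$ that lie in a single element of $\xi$. Let $t(C)$ be the least integer power of $B$ such that, on some such subset, $U$ takes values in an interval of that length. Put $t(C)=\infty$ if there is none. By Lemma~\ref{atoms}, $t(C)>0$.

When $t(C)<\infty$, let $\cF$ be the partition of $C$ by $\xi$, by $Q_j$, and by the $B$-adic interval of length $t(C)$ that contains $U$. A subset realizing $t(C)$ meets at most $2C_2$ elements of $\cF$. Hence the points of $C$ that violate
\begin{equation}\label{mass}
m_x^{\xi'}(\cF(x))\ge\e/(2C_2)
\end{equation}
have conditional measure at most $3\e$.

Let $E$ be the set of points $x$ such that
\begin{enumerate}
\item $\kappa(\n,A^jx)\ge\Lambda'$;
\item $J_j(x)\le\log K$;
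\item $\n A^jx$ is good;
\item $r'_j(x)=r_j(x)$ and $m_x^{\xi'}(\xi(x))\ge1-\e$;
\item \eqref{mass} holds.
\end{enumerate}
The function $m_x^{\xi'}(\xi(x))$ has the same distribution as $m_x^{\n^{-1}\xi}(\xi^{-j}(x))$, which tends to $1$. So (4) fails on a set of measure at most $\e$ when $j$ is large. Conditions (3) and (4) imply $t(\xi'(x))<\infty$. Altogether, conditions (2)--(5) hold outside a set of measure $7\e$. It remains to show that $m(E)\le\e$.

For $x\in E$, formula \eqref{scale} and conditions (1), (3), (4) give
$$
t(\xi'(x))\le2B\Lambda\,r_j(x)e^{-\Lambda'}=\delta r_j(x)/B^2<s_{j+1}(x).
$$
So $U(y)\in I_{j+1}(x)$ for every $y\in\cF(x)$. By (2), $Q_{j+1}(x)\in\mathcal Q(y)$ for all these $y$.

Now choose $x$ and $y$ independently in the same element of $\xi'$. By \eqref{mass}, the event $\{x\in E,\ y\in\cF(x)\}$ has probability at least $m(E)\e/(2C_2)$. Given $y$, its probability is at most $\omega\,\#\mathcal Q(y)$, by the second property of good points. By \eqref{doob}, $m(E)\e/(2C_2)\le\omega K$. Hence $m(E)\le\e$, and \eqref{tail} follows.
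\end{proof}

The next lemma is a variant of the theorem of Moore and Schmidt \cite{MS} that tight cocycles are coboundaries.

\begin{lemma}\label{rescale}
After a rescaling of $u$, we have $\eta=0$, and $\kappa(\n,\cdot)\to0$ in measure as $\chi(\n)\to0$.
\end{lemma}

\begin{proof}
The formula $S_\n F(x,s)=F(\n x,s+\kappa(\n,x))$ defines a unitary action on $L^2(Y\times\R)$. Let $\mathcal C_t$ be the closed convex hull of the functions $S_\n1_{Y\times[0,1]}$ with $|\chi(\n)|\le t$, and let $F_t$ be its element of least norm. Every $F\in\mathcal C_t$ satisfies $\|F-F_t\|^2\le\|F\|^2-\|F_t\|^2$. Therefore $F_t$ converges to some $F_0\in\bigcap_{t>0}\mathcal C_t$ as $t\to0$. If $|\chi(\n)|\le t$, then $S_\n F_0\in\mathcal C_{2t}$. The same inequality now shows that $S_\n F_0\to F_0$ as $\chi(\n)\to0$.

By Lemma~\ref{tight}, no mass escapes to $s=\pm\infty$ in $\mathcal C_1$. So $F_0(x,\cdot)$ is a probability density for almost every $x$, and the last convergence also holds in $L^1$. Define $b(x)$ by $\int\arctan(s+b(x))F_0(x,s)\,ds=0$. This number depends continuously on the density, and for $S_\n F_0$ it equals $b(\n x)+\kappa(\n,x)$. Rescaling by $b$ gives the second assertion.

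The cocycle identity gives
$$
\kappa(\ba,\n x)-\kappa(\ba,x)=\kappa(\n,fx)-\kappa(\n,x).
$$
So $\kappa(\ba,\cdot)$ is now $\cZ_\chi$-measurable, and by (c) it is constant on the classes of $\cR$. Hence $\eta(fx,fy)=\eta(x,y)$, and $\eta=0$ by Lemma~\ref{basic}(2).
\end{proof}

\subsection{Invariance of transverse measures}\label{s-transverse}
We use the rescaling of Lemma~\ref{rescale}, but keep the intervals and the functions $J_j$ as they were defined. The map $\mathbf p=(u,\tau):\cR\to\R^2$ is now additive. It is equivariant under the matrices
$$
L(\n,x)=\operatorname{diag}\big(e^{\kappa(\n,x)},e^{\chi(\n)}\big).
$$
Let $\nu_x^D$ be the distribution of $\mathbf p(x,\cdot)$ on $\xi_{-D}(x)$. We normalize measures on $\R^2$ by the integral of a fixed nonnegative, compactly supported, continuous function that is positive at $0$.

\begin{lemma}\label{limit}
For almost every $x$, the normalized measures $\nu_x^D$ converge vaguely, as $D\to\infty$, to a Radon measure $\bar\nu_x$ whose support contains $0$. Moreover, $\bar\nu_{\n x}$ is proportional to $L(\n,x)_*\bar\nu_x$.
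\end{lemma}

\begin{proof}
Let $\gamma$ be the standard Gaussian density, and equip $Y\times\R^2$ with the measure $dm\,\gamma(w)dw$. Let $\tilde\xi_D$ be the measurable partition in which $(x,w)$ is equivalent to $(y,w+\mathbf p(x,y))$ for $y\in\xi_{-D}(x)$. The conditional distribution of the second coordinate on $\tilde\xi_D(x,w)$ is proportional to $\gamma$ times the translate of $\nu_x^D$ by $w$.

By the reverse martingale theorem, these distributions converge weakly almost everywhere. The limit is the conditional distribution given $\bigcap_D\tilde\xi_D$. It is a probability measure, and its support contains $w$ almost surely. This proves the first assertion.

Modulo null sets, $\bigcap_D\tilde\xi_D$ consists of the measurable sets saturated by the relation $(x,w)\sim(y,w+\mathbf p(x,y))$, $y\in\cR(x)$. Indeed, if a set agrees almost everywhere with a $\tilde\xi_D$-saturated set $E_D$ for each $D$, then it agrees with the saturated set $\liminf E_D$. So the limit does not change when $\xi$ is replaced by $\n^{-1}\xi$. This proves the second assertion.
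\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
By Lemmas~\ref{rescale} and~\ref{limit}, the map $x\mapsto\bar\nu_x$ is $\cZ_\chi$-measurable. By (c), $\bar\nu_y=\bar\nu_x$ for $y\in\cR(x)$. On the other hand, for large $D$ the measure $\nu_x^D$ is the translate of $\nu_y^D$ by $\mathbf p(x,y)$. So $\mathbf p(x,y)$ belongs to the closed group $G_x$ of translations that preserve $\bar\nu_x$ up to a factor.

It follows that all $\nu_x^D$, and hence $\bar\nu_x$, are supported on $G_x$. Thus $\bar\nu_x$ is a Haar measure on $G_x$ multiplied by a positive character. We have $G_{\n x}=L(\n,x)G_x$, and both entries of $L(j\ba,x)$ tend to infinity in measure. The distance from $0$ to the other components of $G_x$ has an $f$-invariant distribution, so it must be infinite. Hence $G_x$ is a linear subspace. Its dimension is constant by ergodicity, and is positive by Lemma~\ref{atoms}.

Suppose that $G_x=\R^2$. Then $\bar\nu_x$ has density proportional to $e^{a_1(x)u+a_2(x)\tau}$. The number $e^{J_j(x)}$ is the ratio of the $\nu^{j\ell}_{A^jx}$-measures of two rectangles $I\times Q\supset I\times Q'$ that contain $0$. Here $|Q|\le1$ and $|Q'|\le2e^{-\ell\chi(\ba)}|Q|$. When $r'_j(x)=r_j(x)$, all their sides are bounded above and below by positive functions of $A^jx$ that do not depend on $j$. The convergence in Lemma~\ref{limit} is uniform on such compact families of rectangles. Therefore
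$$
J_j(x)\ge\ell\chi(\ba)-|a_2(A^jx)|-1
$$
outside a set whose measure tends to $0$ as $j\to\infty$. For large $\ell$ this contradicts Lemma~\ref{predict}.

So $G_x$ is a line that contains all the vectors $\mathbf p(x,y)$. By (a) and Lemma~\ref{atoms} it is not a coordinate axis. Its slope $c(x)$ satisfies \eqref{slope}. The second relation in \eqref{slope} shows that $\kappa$ is cohomologous to $\chi$, so $\tilde\chi=\chi$.
\end{proof}

\subsection{Conclusion of the proof}\label{s-conclusion}
We return to the space $Y$ of Lemma~\ref{frames}. Apply Lemma~\ref{basic}(3) to $\cW$ and to the three inclusions
$$
\{\emptyset,Y\}\subset\cZ\subset\cZ\vee\cB\subset\{\text{all measurable sets}\}.
$$
The left sides add up to $\h(\cW)$. By the Abramov--Rokhlin formula, the right sides add up to $\h_m(f)$. These numbers are equal and finite, so all three inequalities are equalities. Together with Lemma~\ref{independent}, this gives
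\begin{equation}\label{AR}
\h(\cW_\cZ)-\h(\cW_{\cZ\vee\cB})=\h_\lambda(\ao(\ba))=\sum_{j=1}^{d_0}\chi_j(\ba).
\end{equation}

Let $\cW'_i$ and $\cT'_j$ be the intersections of $\cW_i$ and $\cT_j$ with $\cW_\cZ$. The left side of \eqref{AR} is the sum of the differences $\h(\cT'_j)-\h(\cT'_{j-1})$. By Lemma~\ref{ruelle}, the $j$-th difference is at most $\chi_j(\ba)$, so it equals $\chi_j(\ba)>0$. In particular $\tau_j$ does not vanish identically on $\cT'_j$.

Let $\sigma(j)$ be the least $i$ such that $\tau_j$ does not vanish identically on $\cW'_i\cap\cT'_j$. For $i=\sigma(j)$, Proposition~\ref{key} applies to this leaf relation with $u=u_i$ and $\tau=\tau_j$. Indeed, (a) and (b) hold by the choice of $i$, and (c) holds because $\cZ_{\chi_j}\subset\cZ$. We obtain
\begin{equation}\label{match}
\tilde\chi_{\sigma(j)}=\chi_j,\qquad \tau_j=c_j\,u_{\sigma(j)}\ \text{ on }\ \cW'_{\sigma(j)}\cap\cT'_j,\qquad c_j\ne0 .
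\end{equation}

The map $\sigma$ is injective. Suppose that $\sigma(j')=\sigma(j)=i$ with $j'<j$. On $\cW'_i\cap\cT'_{j'}$ we have $\tau_j=0$, and so $u_i=0$ by \eqref{match}. Then $\tau_{j'}=0$ on this relation, which contradicts the definition of $\sigma(j')$.

Hence every exponent of $\ao$ that is positive on $\ba$ is an exponent of $(\alpha,\mu)$, with at least the same multiplicity. Replacing $\ba$ by $-\ba$ gives the remaining exponents.

Suppose now that $\dim M=\dim X$. Then the exponents coincide and $\mu$ is hyperbolic. By Ruelle's inequality,
\begin{equation}\label{pesin}
\sum_j\chi_j(\ba)=\h_\lambda(\ao(\ba))\le\h_\mu(f)\le\sum_i\tilde\chi_i(\ba)=\sum_j\chi_j(\ba).
\end{equation}
So Pesin's entropy formula holds for $f$, and in the same way for $f^{-1}$. By Ruelle's inequality it then holds for almost every ergodic component.

We now apply Ledrappier's theorem \cite{L1}: \emph{if an ergodic hyperbolic measure of a $\Ce$ diffeomorphism satisfies Pesin's formula, then its conditional measures on unstable manifolds are equivalent to the leaf volume; if the formula also holds for the inverse, then the measure is absolutely continuous.} This completes the proof of Theorem~\ref{exponents}. \qed

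\section{Proof of Theorems~\ref{unique} and~\ref{main}}

\subsection{Reduction to automorphisms of a nilmanifold}
It suffices to prove Theorem~\ref{unique} for a finite index subgroup of $\Zk$. Indeed, large measures for $\Zk$ exist and are large for the subgroup, and the exponents are determined by their restrictions to the subgroup.

Every homeomorphism of $X$ lifts to the canonical finite nilmanifold cover. The lifts of the elements of $\alpha$ form an extension of $\Zk$ by a finite group, so a finite index subgroup of $\Zk$ lifts to an action. The map $h$ lifts to a semiconjugacy that is homotopic to the identity and commutes with the deck group. A large measure lifts to a large measure invariant under the deck group. So the theorem for the cover implies the theorem for $X$.

Finally, $\ao$ permutes the finitely many fixed points of a hyperbolic element, so a finite index subgroup fixes one of them. We take it as the origin. We may thus assume that $M=X=N/\Gamma$ and that $\ao$ acts by automorphisms. By Theorem~\ref{exponents}, every ergodic large measure is absolutely continuous and has the exponents of $\ao$. It remains to prove uniqueness and injectivity.

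\subsection{The semiconjugacy along unstable manifolds}
Fix an ergodic large measure $\mu$. We keep the notation of the previous sections. We will need an elementary lemma.

\begin{lemma}\label{elimination}
Let $\psi:\R^r\times\R^s\to\R^r$ be continuous, let $\sigma$ be a permutation of $\{1,\dots,r\}$, and let $c_1,\dots,c_r\neq0$. Suppose that, for $(w,t)$ and $(w',t)$ in a set of full Lebesgue measure,
$$
\psi_j(w',t)-\psi_j(w,t)=c_j\,(w'_{\sigma(j)}-w_{\sigma(j)})
$$
whenever $w_i=w'_i$ for all $i>\sigma(j)$ and $\psi_l(w,t)=\psi_l(w',t)$ for all $l>j$. Then $(w,t)\mapsto(\psi(w,t),t)$ is a homeomorphism.
\end{lemma}

\begin{proof}
We use induction on $r$. Let $i=\sigma(r)$. By Fubini's theorem and continuity, $\psi_r=c_rw_i+b(w_{i+1},\dots,w_r,t)$ with $b$ continuous. So replacing the variable $w_i$ by $\psi_r$ is a homeomorphism that preserves null sets. Regard $\psi_r$ as a further parameter. For fixed parameters, $w_i$ is a function of $w_{i+1},\dots,w_r$. Hence $\psi_1,\dots,\psi_{r-1}$ satisfy the hypothesis in the remaining $r-1$ variables.
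\end{proof}

\begin{lemma}\label{degree}
For almost every $x$, the map $\phi(x,\cdot):W^u(x)\to N^u$ takes the value $e$ only at $x$, and its local degree at $x$ is $\pm1$.
\end{lemma}

\begin{proof}
By \eqref{pesin}, $\h_m(f)=\h_\lambda(\ao(\ba))$. So $\cZ$ has zero entropy, by Lemma~\ref{independent}. Lemma~\ref{basic}(3) gives $H(\xi_n|\xi_0\vee\cZ)=H(\xi_n|\xi_0)$ for all $n>0$. Thus $\cZ$ is independent of every $\xi_n$ given $\xi_0$, which means that $\cZ$ is $\xi_0$-measurable. Hence $\cW_\cZ=\cW$, and the primes in \eqref{match} can be dropped.

By \eqref{slope}, the sign of $c_j$ is invariant, hence constant. Also Lemma~\ref{basic}(2) applies on $\cW$ to the function $\eta_{\sigma(j)}(\hat x,\hat y)+\log|c_j(\hat y)|-\log|c_j(\hat x)|$. Therefore
\begin{equation}\label{parallel}
c_j(\hat y)e^{\eta_{\sigma(j)}(\hat x,\hat y)}=c_j(\hat x)\qquad\text{on }\cW .
\end{equation}

The conditional measures on $W^u$ are equivalent to volume. By \eqref{picocycle} and \eqref{fibers}, the fiber of $\pi_q(x,\cdot)$ through a regular point $y$ is $V_{q-1}(y)$. Apply Fubini's theorem repeatedly to the submersions of Lemma~\ref{submersion}. It shows that, for almost every $\hat x$, a given set of full measure in $Y$ contains the lift along $\cW$ of Lebesgue almost every point of each $V_q(x)$.

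Divide the indices $1,\dots,d$ into blocks according to the spaces $E_q$. Since the exponents coincide, $\sigma$ is a permutation that preserves each block. Let $i$ be the last index of the $q$-th block, and put $N^q=N_i$. This subgroup is $\mathbb K$-invariant, and $N^q/N^{q-1}$ is a vector group. For $j>i$ we have $\sigma(j)>i$, so $\tau_j$ vanishes on $\cW_i\cap\cT_j$. Descending induction on $j$ gives $\cW_i\subset\cT_i$. By continuity of $\phi(x,\cdot)$ we conclude that
$$
\phi(x,V_q(x))\subset N^q\qquad\text{for almost every }x\text{ and all }q .
$$

It follows that $\phi(x,\cdot)\bmod N^{q-1}$ is constant on the fiber of $\pi_q(x,\cdot)$ through almost every point of $V_q(x)$. Since $\pi_q(x,\cdot)$ is a submersion, it is constant on every fiber. So on $V_q(x)$ we have
$$
\phi(x,y)\bmod N^{q-1}=\psi(\pi_q(x,y))
$$
for a continuous map $\psi:E_q(x)\to N^q/N^{q-1}$ with $\psi(0)=0$.

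Write $\varkappa^{-1}\psi$ in the basis $\mathbf e$ of a typical point $\hat x$ and in the chosen basis of $N^q/N^{q-1}$. Let $y,y'\in V_q(x)$ be typical, with $w=\pi_q(x,y)$ and $w'=\pi_q(x,y')$. For $i$ in the $q$-th block, their lifts are $\cW_i$-equivalent exactly when the coordinates of $w$ and $w'$ beyond the $i$-th agree. In that case
$$
u_i(\hat y,\hat y')=e^{\eta_i(\hat x,\hat y)}(w'_i-w_i).
$$
In the same way, $\cT_j$ and $\tau_j$ are read off from the coordinates of $\psi(w)$ and $\psi(w')$. So \eqref{match} and \eqref{parallel} give the hypothesis of Lemma~\ref{elimination}, with $s=0$ and constants $c_j(\hat x)$. Hence $\psi$ is a homeomorphism.

If $y\in V_q(x)\setminus V_{q-1}(x)$, then $\pi_q(x,y)\ne0$, and so $\phi(x,y)\neq e$. This proves the first assertion.

For the second, we show by induction on $q$ that $\phi(x,\cdot):V_q(x)\to N^q$ has local degree $\pm1$. Choose coordinates $(v,w)$ on $V_q(x)$ centered at $x$, with $w=\pi_q(x,\cdot)$. In exponential coordinates on $N^q$ the map has the form $(\phi'(v,w),\psi(w))$, where $\phi'(\cdot,0)$ is its restriction to $V_{q-1}(x)$. The homotopy $(\phi'(v,tw),\psi(w))$, $0\le t\le1$, vanishes only at the origin. So the local degree is the product of the local degrees of $\phi'(\cdot,0)$ and $\psi$.
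\end{proof}

\subsection{Conclusion of the proof}\label{s-unique}
Let $\mu_1$ and $\mu_2$ be ergodic large measures, possibly equal. We can use the same $\ba$ for both, since their exponents agree. For a typical point $x$ of either measure, write $\phi^u_x=\phi(x,\cdot)$. Let $\phi^s_x:W^s(x)\to N^s$ be the corresponding map for $-\ba$.

For almost every $x$ there are closed discs $D^u\subset W^u(x)$ around $x$ such that $\phi^u_x(\partial D^u)$ avoids any given compact subset of $N^u$. Indeed, by Lemma~\ref{degree}, the function $|\log\phi^u_x|$ has a positive minimum on the boundary of a local unstable disc. Take times $n$ at which $f^{-n}x$ lies in a set where this minimum is bounded below. The images under $f^n$ of the local discs at $f^{-n}x$ have the required property, because $\rho(\ba)$ expands $N^u$. The same holds for stable discs. Let $\Omega_i$ be a Borel set of full measure $\mu_i$ on which these properties and Lemma~\ref{degree} hold, for both $\ba$ and $-\ba$.

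\begin{lemma}\label{intersection}
If $x\in\Omega_1$, $y\in\Omega_2$ and $h(x)=h(y)$, then $x=y$.
\end{lemma}

\begin{proof}
Since $h$ is homotopic to the identity, $h(z)=\Delta(z)z$ for a continuous map $\Delta:X\to N$. Multiplication $N^u\times N^s\to N$ is a diffeomorphism. Take discs $D^u\subset W^u(x)$ and $D^s\subset W^s(y)$ as above, and define
$$
\Phi:D^u\times D^s\to N,\qquad \Phi(z,z')=\phi^u_x(z)\,\phi^s_y(z')^{-1}.
$$
By Lemma~\ref{degree}, $\Phi$ has degree $\pm1$ over $e$. If the discs are large enough, the image of the boundary avoids the compact set of all elements
$$
\exp\big(t\log(\Delta(z)\Delta(z')^{-1})\big),\qquad z,z'\in X,\quad 0\le t\le1 .
$$
By homotopy invariance of the degree, the equation $\Phi(z,z')=\Delta(z)\Delta(z')^{-1}$ has a solution. For this solution $\Delta(z)^{-1}\phi^u_x(z)=\Delta(z')^{-1}\phi^s_y(z')$, and hence
$$
z=\Delta(z)^{-1}\phi^u_x(z)h(x)=\Delta(z')^{-1}\phi^s_y(z')h(y)=z' .
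$$
Then $\Delta(z)=\Delta(z')$, so $\phi^u_x(z)=\phi^s_y(z')\in N^u\cap N^s=\{e\}$. By Lemma~\ref{degree}, $x=z=z'=y$.
\end{proof}

Taking $\mu_1=\mu_2$, we see that $h$ is injective on a set of full measure. In general, $h(\Omega_1)\cap h(\Omega_2)$ has full Haar measure, and over this set the inverses of $h|_{\Omega_1}$ and $h|_{\Omega_2}$ agree. Each $\mu_i$ is the image of $\lambda$ under the corresponding inverse, so $\mu_1=\mu_2$. The ergodic components of a large measure are large. Hence there is only one large measure, and it is ergodic. This proves Theorem~\ref{unique}, and with it Theorem~\ref{main}. \qed

\end{document}
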